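# The Size of Centralizers of Nonlinearizable Germs and Circle Diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** *The rotation numbers of the maps commuting with a nonlinearizable holomorphic germ, or with a nonlinearizable analytic circle diffeomorphism, form a proper subgroup of* **R/Z**. *Pérez-Marco showed that this subgroup can be uncountable, and its optimal size has remained an open problem. We determine, up to a $C^1$ change of variable, all the subsets of such groups: they are exactly the increasing countable unions of sets with doubly exponential gaps. The answer is the same for germs and for circle diffeomorphisms. In particular, the Hausdorff measure with gauge $\gamma$ vanishes on all these groups if and only if $\gamma(t)=O(1/\log\log(1/t))$. The proof rests on a linearization theorem for commuting sequences, which makes no Diophantine assumption on the individual maps.*

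*AMS Subject Classification: 37F50, 37E10*

## 1. Introduction.

Let $f$ be either a germ $f(z)=e^{2\pi i\alpha}z+O(z^2)$ in Diff(**C**,0), or an orientation-preserving real-analytic diffeomorphism of the circle with rotation number $\alpha$. Suppose that $\alpha$ is irrational. We call $f$ *linearizable* if it is analytically conjugate to the rotation by $\alpha$, and *nonlinearizable* otherwise. By the work of Yoccoz, the rotation numbers which force linearizability are the Brjuno numbers for germs [Yo1], and the numbers in the class $\mathcal H$ for circle diffeomorphisms [Yo2].

Let $f$ be nonlinearizable, and let Cent$(f)$ be its analytic centralizer. This group is abelian, and the rotation number maps it isomorphically onto a proper subgroup $G(f)$ of **R/Z** (see [Bi1] for germs; for the circle this follows from Denjoy's theorem). Describing the groups $G(f)$ extends the linearization problem from a single number to a whole group. Moser [Mo] found that finite subsets of $G(f)$ have good simultaneous rational approximations, and for germs Biswas [Bi2] strengthened this to the failure of a Brjuno-type condition. In the other direction, Pérez-Marco [PM2] constructed examples where $G(f)$ contains a Cantor set.

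Little has been known about how large $G(f)$ can be. For germs it has zero capacity [PM3]. It contains no Brjuno number, so by [SR] it has zero Hausdorff measure for the gauges $(\log(1/t))^{-s}$, $s>2$. This reasoning cannot lower the exponent, since $2$ is critical for the set of non-Brjuno numbers [BR]. Avila, Cheraghi and Eliad [ACE] record the optimal size of $G(f)$ as an open problem, for both germs and circle diffeomorphisms. We solve this problem, the optimum being taken over all nonlinearizable $f$.

Put $E(x)=\exp(-\exp x)$. Call a set $K\subset\mathbf{R/Z}$ *lacunary* if for every $M>0$ there is $\delta\in(0,1/M)$ such that no two points of $K$ are at a distance in the interval $[E(M/\delta),\delta]$.

**Theorem 1.** *For a set $A\subset\mathbf{R/Z}$ the following are equivalent.*

*(i) $A$ is the union of an increasing sequence of lacunary sets.*

*(ii) $A$ admits a bi-Lipschitz embedding into $G(f)$ for some nonlinearizable germ $f$.*

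*(iii) $A$ admits a bi-Lipschitz embedding into $G(f)$ for some nonlinearizable analytic circle diffeomorphism $f$.*

*When these hold, the embeddings can be chosen to be restrictions of $C^1$ diffeomorphisms of* **R/Z** *arbitrarily close to the identity.*

Thus the gaps are the only metric restriction on subsets of centralizers. The theorem does not decide whether a given subgroup is equal to some $G(f)$, and it puts no restriction on countable sets. It does give the exact Hausdorff size. By a *gauge* we mean a continuous increasing concave function $\gamma$ with $\gamma(0)=0$, and $\mathcal H^\gamma$ denotes the associated Hausdorff measure.

**Theorem 2.** *Let $\gamma$ be a gauge. Then $\mathcal H^\gamma(G(f))=0$ for every nonlinearizable germ $f$ if and only if*
$$\gamma(t)=O\left(\frac1{\log\log(1/t)}\right)\quad\text{as }t\to0.$$
*The same is true for analytic circle diffeomorphisms.*

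The main step is the following linearization theorem.

**Theorem 3.** *Let $(f_j)$ be either commuting germs which are univalent on a common disc, or commuting analytic circle diffeomorphisms whose lifts $F_j$ extend holomorphically to a common strip on which the $F_j-id$ are uniformly bounded. Suppose that their rotation numbers $t_j>0$ decrease to $0$, and that*
$$\limsup_{j\to\infty}\ t_j\log\log\frac1{t_{j+1}}<\infty.$$
*Then one analytic change of coordinate linearizes all the $f_j$, and every map commuting with all of them.*

Theorem 11 shows that the condition is sharp, already for maps of finite order. Double logarithms first entered this subject in Pérez-Marco's theorem [PM1], extended to commuting germs in [Bi2]. Those results assume that there are no small periodic orbits, and they require a series to converge. Here periodic orbits are allowed, and the terms need only be bounded.

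We use Yoccoz's renormalization, adapted to commuting maps in [Bi2], but we carry it out along a trajectory of the vector field $i(F_0-id)$, far beyond the region where $F_0$ is close to a rotation. If a trajectory never leaves the domain, its quotient is a complete cylinder. The other maps then act on it by translations, as in the classical theory of parabolic centralizers, and the sequence is linearizable. If every trajectory leaves, a length–area argument and Carleman's method [Ca] show that each occurrence of strong nonlinearity *enlarges* the renormalized domain. This gain is why no series appears.

The examples in Section 5 are a quantitative version of the construction of [PM2], in the form with entire functions due to Chéritat [Ch].

## 2. Commuting Sequences.

We treat the two cases together. A circle diffeomorphism is lifted to **R**. A germ is lifted by $z=e^{-2\pi i\zeta}$ to a map $\zeta\mapsto\zeta+t+o(1)$, defined for $\operatorname{Im}\zeta$ near $-\infty$. This reverses the sign of the rotation number, which is harmless because conjugation by $z\mapsto\bar z$ reverses it again. Put
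$$S_a=\{|\operatorname{Im}\zeta|<a\}\ \text{ (circle case)},\qquad S_a=\{\operatorname{Im}\zeta<a\}\ \text{ (germ case)}.$$
The *base* is **R** in the circle case and $-i\infty$ in the germ case. *Near the base* means on some nonempty $S_a$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants.

Let $W$ be holomorphic and $1$-periodic on $S_a$, with $|W|\le m$. Let $W_0$ be its mean on horizontal lines; in the germ case this is its limit at the base. Estimating Fourier coefficients gives, on $S_{a-D}$ for $D\ge1$,
$$|W-W_0|\le m/100,\qquad |W-W_0|+|W'|\le Cme^{-2\pi D}.\tag{1}$$

A *system* on $S_a$ is a sequence of maps $F_j=id+V_j$, $j\ge0$, with the following properties.

- The $V_j$ are holomorphic, bounded and $1$-periodic on $S_a$, and the $F_j$ commute near the base.
- In the circle case, each $F_j$ restricts to a diffeomorphism of **R**, with translation number $t_j$. In the germ case, $V_j$ has a real limit $t_j$ at the base.
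- We have $t_0\le1/2$ and $0<t_{j+1}\le t_j/2$.

We write $F=F_0$ and $V=V_0$. If $|V_j|\le m$ for all $j$, then by analytic continuation the maps commute on $S_{a-m}$, and there
$$V_j\circ F-V_j=V\circ F_j-V.\tag{2}$$
A system is *tame* if the functions $V_j/t_j$ are uniformly bounded near the base. We first recall the familiar passage from maps close to the identity to a vector field (compare [Na]).

**Proposition 4.** *If a system is tame, then one analytic change of coordinate linearizes every germ, or circle diffeomorphism, that commutes with all its maps.*

**Proof:** A subsequence of $V_j/t_j$ converges near the base to a periodic holomorphic function $v$. Let $G$ be a lift commuting with all the $F_j$. Dividing $G(\zeta+V_j(\zeta))-G(\zeta)=V_j(G(\zeta))$ by $t_j$ and passing to the limit gives $G'v=v\circ G$.

In the germ case, $v\to1$ at the base. In the circle case, $V_j$ takes the value $t_j$ somewhere on **R**, so $v\not\equiv0$. The real zeros of $v$ then form a finite set modulo $1$, invariant under every $F_j$. This set is empty, because an invariant set of $k\geq1$ points forces $kt_j\in\mathbf Z$.

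In both cases, a suitable multiple of a primitive of $1/v$ commutes with the unit translation and conjugates every such $G$ to a translation. $\diamond$

We also need the standard quasiconformal construction of Fatou coordinates. It uses two facts from [AB] about the solution $w^\mu$ of the Beltrami equation fixing $0,1,\infty$, for $\|\mu\|_\infty\le1/2$. First, $|w^\mu(z)-z|\le C\|\mu\|_\infty$ for $|z|\le2$. Second, $w^{\mu_n}\to id$ locally uniformly if $\mu_n\to0$ almost everywhere.

Given a real interval $I$ containing $0$, let $N_r$ be the set of points at distance less than $r$ from $iI$.

**Proposition 5.** *Let $P$ be holomorphic on $N_{80}$, with $|P(u)-u-1|\le\epsilon$, where $\epsilon$ is less than a small absolute constant. Then there is a univalent map $\Phi$ on $N_{50}$ such that*
$$\Phi(0)=0,\qquad|\Phi'-1|\le C\epsilon,\qquad\Phi\circ P=\Phi+1\ \text{ where both sides are defined}.$$
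*If $I=-I$ and $P$ is real on the reals, so is $\Phi$. If $I$ is unbounded below and $P(u)-u\to1$ as $\operatorname{Im}u\to-\infty$, then $\Phi'\to1$ there.*

**Proof:** Take a smooth function $\chi(y)$ with values in $[0,1]$ and $|\chi'|\le1$, equal to $1$ for $iy\in N_{65}$ and to $0$ for $iy\notin N_{70}$. Take it even if $I=-I$. On $0\le x\le1$ put
$$\Theta(x+iy)=x+iy+x\chi(y)\,(P(iy)-iy-1).$$
This map is $O(\epsilon)$-close to the identity in $C^1$. Extend its Beltrami coefficient $\mu$ periodically, and let $w=w^\mu$. Then $w(z+1)=w(z)+1$.

The map $\Phi=w\circ\Theta^{-1}$ is conformal on the image of the strip, and $\Phi(P(iy))=\Phi(iy)+1$ where $\chi=1$. This relation extends $\Phi$ holomorphically to $N_{60}$, using a bounded number of iterates of $P^{\pm1}$. The extension satisfies $\Phi(u)=w(u+O(\epsilon))$.

Each map $z\mapsto w(z+z_0)-w(z_0)$ fixes $0,1,\infty$, so it equals $z+O(\epsilon)$ for $|z|\le2$. Hence $\Phi(u)-\Phi(u')=u-u'+O(\epsilon)$ when $|u-u'|\le1$. Cauchy's estimate gives the bound on $\Phi'$, and univalence follows because $N_{50}$ is convex.

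The construction preserves real symmetry. Under the last hypothesis, $\mu\to0$ as $\operatorname{Im}z\to-\infty$, and the same argument gives $\Phi'\to1$. $\diamond$

## 3. Renormalization along a Trajectory.

Let $0<T\le\infty$. Put $I=(-T,T)$ in the circle case and $I=(-\infty,T)$ in the germ case. A *trajectory* of a system is a solution $\psi$ of $\psi'=V(\psi)$, defined along $iI$, which issues from the base. This means that $\psi(0)$ is real in the circle case, and that $\operatorname{Im}\psi(iy)\to-\infty$ as $y\to-\infty$ in the germ case. A trajectory may come arbitrarily close to fixed points of $F$, and it may pass through regions where $V/t_0$ is very large or very small.

**Proposition 6.** *Consider a system on $S_c$ with $|V_j|\le m$ and $|V_j'|\le\epsilon$ for all $j$, where $\epsilon$ is less than a small absolute constant. Let $\psi$ be a trajectory contained in $S_{c-100m}$. Then $\psi$ extends to $N_{90}$, and there is a system $\tilde F_j=id+\tilde V_j$, $j\ge1$, on $S_{\tilde a}$ with*
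$$\tilde a\ge(1-C\epsilon)T,\qquad|\tilde V_j|\le3,\qquad\tilde t_j=t_j/t_0.$$
*There is also a holomorphic map $\Phi$ on $N_{50}$, with $\Phi(0)=0$ and $|\Phi'-1|\le C\epsilon$, such that*
$$|\tilde V_j(\Phi(u))|=(1+O(\epsilon))\left|\frac{V_j(\psi(u))}{V(\psi(u))}\right|\qquad(u\in N_3,\ \Phi(u)\in S_{\tilde a}).\tag{3}$$
*If the new system is tame, so is the original one. If $T=\infty$, both are tame.*

**Proof:** Since $|V|\le m$, the solution extends to $N_{90}$ with values in $S_{c-10m}$. Its derivative does not vanish, and $(\log\psi')'=V'(\psi)=O(\epsilon)$. So for $u\in N_{80}$, the map $\psi$ is injective on the disc of radius $10$ about $u$, with derivative $(1+O(\epsilon))V(\psi(u))$ there.

Put $Q_j=(V_j\circ\psi)/(V\circ\psi)$. Where $|Q_j(u)|<5$, there is a unique point $P_j(u)$ in this disc with $\psi(P_j(u))=F_j(\psi(u))$. It depends holomorphically on $u$, and
$$P_j(u)-u=(1+O(\epsilon))Q_j(u),\qquad Q_j'=V_j'(\psi)-V'(\psi)Q_j.\tag{4}$$
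By local injectivity of $\psi$, the maps $P_j$ and $P_k$ commute in regions where $|Q_j|,|Q_k|\le3$. Since $Q_0=1$, Proposition 5 applies to $P_0$ and provides $\Phi$.

Fix $j\ge1$. We must show that $Q_j$ remains bounded along the whole trajectory. In the germ case, $Q_j\to t_j/t_0\le1/2$ at the base. In the circle case, commutation and $0<t_j<t_0$ give $id<F_j<F$ on **R**, so $0<Q_j(0)<1$. Let $J$ be the largest subinterval of $I$ issuing from the base on which $|Q_j(iy)|<2$. By (4), $|Q_j|\le2+O(\epsilon)$ within distance $40$ of $iJ$.

The map $\tilde F_j=\Phi\circ P_j\circ\Phi^{-1}$ is therefore defined within distance $20$ of the almost vertical curve $\Phi(iJ)$. It moves points by $(1+O(\epsilon))|Q_j|\le3$, and it commutes with the unit translation. It thus extends by periodicity to a strip, or half-plane, whose boundary is at distance at least $5$ from $\Phi(iJ)$.

The mean of $\tilde V_j=\tilde F_j-id$ lies in $(0,1)$. In the circle case this holds because $0<\tilde V_j<1$ on **R**. In the germ case, $P_j(u)-u\to t_j/t_0$ and $\Phi'\to1$ at the base, so the mean is $t_j/t_0$. By (1), $|\tilde V_j|\le1.03$ on $\Phi(iJ)$, and hence $|Q_j|<3/2$ on $iJ$. This forces $J=I$.

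All the $\tilde F_j$ are now defined on $S_{\tilde a}$, where $\tilde a=\operatorname{Im}\Phi(iT)$, or $\tilde a=\infty$ if $T=\infty$. They commute and satisfy (3). In the germ case we have already computed $\tilde t_j$. In the circle case, $\Phi\circ\psi^{-1}$ extends to a diffeomorphism of **R** which conjugates $F$ to the unit translation and $F_j$ to $\tilde F_j$. It differs from $\xi\mapsto\xi/t_0$ by a bounded function, so $\tilde t_j=t_j/t_0$.

Suppose that the new system is tame. By (3), the $V_j/t_j$ are uniformly bounded on the image under $\psi$ of the part of $\{|\operatorname{Re}u|<2\}$ near the base. Finitely many forward iterates of this set under $F$ cover, modulo $1$, a neighbourhood of the base. Indeed, in the circle case the set contains a fundamental interval of $F$. In the germ case it is asymptotic to a vertical half-strip of width $4t_0$, while $F-id\to t_0$. By (2), $|V_j\circ F|\le(1+\epsilon)|V_j|$. Hence the original system is tame.

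Finally, if $T=\infty$, each $\tilde V_j$ is a bounded entire function. It is then the constant $\tilde t_j$, and the new system is tame. $\diamond$

## 4. Linearization.

Call a system on $S_a$ *wide* if $|V_j|\le3$ for all $j$ and $a$ exceeds a large absolute constant. By (1), we then have $|V_j'|\le1/a$ on $S_{a-\sqrt a/2}$. So Proposition 6 applies, with $\epsilon=1/a$, to every trajectory contained in $S_{a'}$, where
$$a'=a-\sqrt a.$$

In Propositions 7–9 we fix a wide system which is **not tame**. Define $\tau$ by $1/\tau=\int_0^1d\xi/V(\xi)$ in the circle case, and by $\tau=t_0$ in the germ case. Put $v=V/\tau$. Let $h$ be the primitive of $1/v$ near the base, normalized by $h(0)=0$ in the circle case and by $h(\zeta)-\zeta\to0$ in the germ case. It commutes with the unit translation. In the circle case, $h\circ F-h=\tau(1+O(1/a))$ on **R**. So in both cases
$$\tau=t_0(1+O(1/a)).$$

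Continue $\Psi=h^{-1}$ upwards from the base along vertical lines, using the equation $\Psi'=v(\Psi)$. Let $b(x)$ be the first height $y$ at which $\Psi(x+iy)$ leaves $S_{a'}$. The map $u\mapsto\Psi(x+\tau u)$ is a trajectory, so the last assertion of Proposition 6 shows that *$b(x)$ is finite for every $x$*.

For $\eta<a'$, with $\eta>0$ in the circle case, let $\theta(\eta)$ be the measure of $\{\xi\in[0,1]:|v(\xi+i\eta)|>4\}$. Put
$$g=\frac12\int_{a/2}^{a'}\theta(\eta)\,d\eta.$$

**Proposition 7.** *We have $\theta(\eta)<1$ for all these $\eta$, and $b(x)\ge a'+g$ for some $x$.*

**Proof:** Let $\Omega$ be the open region between the base and the graph of $b$, taken modulo $1$. The map $\Psi$ is holomorphic on $\Omega$. It is injective modulo $1$, as one sees by following the flow of $iv$ back to the base. In the circle case this flow crosses **R** upwards, so the curves $y\mapsto\Psi(x+iy)$, $y>0$, stay in the upper half-plane. In both cases, every one of these curves therefore reaches the height $a'$.

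Let $B_\eta=\{\xi\in[0,1]:\xi+i\eta\in\Psi(\Omega)\}$. The preimage of $B_\eta+i\eta$ meets every vertical line, so its length is at least $1$. That is,
$$\int_{B_\eta}\frac{d\xi}{|v|}\ge1.$$
The part of $B_\eta$ where $|v|>4$ contributes at most $\theta/4$, and the rest has measure at most $1-\theta$. Hence $\theta<1$, and by the Cauchy–Schwarz inequality
$$\int_{B_\eta}\frac{d\xi}{|v|^2}\ge\frac{(1-\theta/4)^2}{1-\theta}\ge1+\frac\theta2.$$
Computing the area of $\Omega$ in the coordinate $\zeta=\xi+i\eta$ gives
$$\int_0^1b(x)\,dx=a'+\int^{a'}\left(\int_{B_\eta}\frac{d\xi}{|v|^2}-1\right)d\eta\ \ge\ a'+g,$$
where the outer integral starts at the base. In the germ case, one first takes the part of $\Omega$ above the curve $h(\mathbf R-iY)$, which lies at height $-Y+o(1)$, and then lets $Y\to\infty$. $\diamond$

Fix such an $x$. Apply Proposition 6 to $\psi(u)=\Psi(x+\tau u)$, with $T=(a'+g)/\tau$. We call the resulting system the *renormalization*. It is not tame, and it is again wide, since
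$$\tilde a\ \ge\ (1-Ca^{-1/2})\,\frac{a+g}{t_0}\ \ge\ \frac32a.\tag{5}$$

Call the system *good* if $|v|\le11$ on $S_{a/2}$, and *bad* otherwise. In the bad case the gain $g$ is large.

**Proposition 8.** *Let $\lambda=\log\log(2/t_0)$. If the system is bad, then $a\le3\lambda$ and $g\ge a^2/(18\lambda)$.*

**Proof:** We follow Carleman's method. Put
$$U=\log^+|v/4|,\qquad\Lambda(\eta)=\int_0^1U(\xi+i\eta)^2\,d\xi.$$
The function $U^2$ has locally Lipschitz gradient, and its Laplacian is $2|\nabla U|^2$ almost everywhere. Therefore
$$\Lambda''=2\int_0^1(U_\xi^2+U_\eta^2)\,d\xi$$
almost everywhere. So $\Lambda$ is convex. It is even in the circle case, and it vanishes near $-\infty$ in the germ case. In both cases it is nondecreasing for $\eta\ge0$.

By the maximum principle, $|v|>11>4e$ at some point of height $a/2$. The submean inequality for $U^2$, on the disc of radius $1/2$ about this point, gives $\Lambda(\eta)\ge\pi/4$ for $\eta\ge a/2+1/2$.

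Since $\theta<1$, the set $\{U>0\}$ on each horizontal line consists of intervals of length at most $\theta$. Wirtinger's inequality gives $\int U_\xi^2\ge(\pi/\theta)^2\Lambda$. The Cauchy–Schwarz inequality gives $(\Lambda')^2\le4\Lambda\int U_\eta^2$. Hence, for $a/2+1/2<\eta<a'$,
$$\Lambda''\ge2\pi^2\Lambda,\qquad\Lambda''\ge\frac{2\pi}{\theta}\Lambda'.$$
The first inequality gives $\Lambda'(a/2+2)\ge1$. Let $L=[a/2+2,\,a'-1]$, an interval of length at least $a/3$. The second inequality gives
$$\exp\left(2\pi\int_L\frac{d\eta}\theta\right)\le\Lambda'(a'-1)\le\Lambda(a')\le\log^2\frac2{t_0},$$
because $|v|\le3/\tau$. Thus $\int_Ld\eta/\theta\le\lambda$. As $\theta<1$, we obtain $a/3\le\lambda$. By the Cauchy–Schwarz inequality, $\int_L\theta\,d\eta\ge(a/3)^2/\lambda$. $\diamond$

In the good case, bounds on the renormalization can be pulled back with almost no loss.

**Proposition 9.** *If the system is good, then $|V|\le2t_0$ on $S_{a/4}$. Moreover, for $0<y\le a/4$ and $j\ge1$,*
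$$\sup_{S_y}\frac{|V_j|}{t_j}\le\left(1+\frac Ca\right)\sup_{S_{\tilde y}}\frac{|\tilde V_j|}{\tilde t_j},\qquad\text{where }\ \tilde y=\left(1+\frac Ca\right)\frac{y+3}{t_0}.$$

**Proof:** The function $v$ takes the value $1$ on **R** in the circle case, and it tends to $1$ at the base in the germ case. By (1),
$$|v-1|+|v'|\le Ce^{-a}\quad\text{on }S_{a/3}.$$
This gives the first assertion. It also shows that $h$ is univalent on $S_{a/3}$, that $|h-id|\le1$ there, and that both $F-id$ and $h\circ F-h$ equal $\tau(1+O(e^{-a}))$ on $S_{a/3-1}$.

By the maximum principle and symmetry, it suffices to estimate $V_j(\zeta)$ when $\operatorname{Im}\zeta=y$. By periodicity we may assume that $x-3\le\operatorname{Re}\zeta\le x-2$. For some $n\le5/\tau$, the point $\zeta_n=F^n(\zeta)$ then satisfies
$$|\operatorname{Re}h(\zeta_n)-x|\le\tau,\qquad|\operatorname{Im}h(\zeta_n)-y|\le2.$$
Thus $\zeta_n=\psi(u)$, where $|\operatorname{Re}u|\le1$ and $|\operatorname{Im}u|\le(y+2)/\tau$. It follows that $\Phi(u)\in S_{\tilde y}$, and (3) gives
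$$|V_j(\zeta_n)|\le(1+C/a)\,t_0\sup_{S_{\tilde y}}|\tilde V_j|.$$

Along the orbit from $\zeta$ to $\zeta_n$, identity (2) gives $|V_j\circ F-V_j|\le C\tau e^{-a}|V_j|$. After at most $5/\tau$ steps, we obtain $|V_j(\zeta)|\le(1+Ce^{-a})|V_j(\zeta_n)|$. Since $t_j=t_0\tilde t_j$, the result follows. $\diamond$

**Proof of Theorem 3:** First pass to a subsequence, choosing each term to be the first whose rotation number is at most half that of the preceding chosen term. This multiplies the bound in the hypothesis by at most $2$. After discarding finitely many terms, the lifts form a system, and for some $B>0$
$$t_j\log\log(1/t_{j+1})\le B\quad\text{for all }j.\tag{6}$$
By Proposition 4, it suffices to show that this system is tame.

We may assume that the system is wide. In the germ case, compactness of normalized univalent functions gives $|V_j|\le3$ on a common half-plane, and a translation of $\zeta$ makes $a$ as large as we please.

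In the circle case, any limit $W$ of a subsequence of the $V_j$ has a real zero. The map $id+W$ commutes with each $F_j$, so the real zero set of $W$ is invariant under each $F_j$. As in Proposition 4, this forces $W\equiv0$. Hence $V_j\to0$ and $V_j'\to0$ uniformly on a smaller strip $S_c$. After discarding finitely many terms, Proposition 6 applies with $m$ arbitrarily small, to the trajectory through $0$ with $T=(c-100m)/m$. It produces a wide system which satisfies (6) with another constant, and whose tameness implies that of the original system.

Suppose now that our wide system is not tame, and renormalize it repeatedly. Level $n$ is a wide system $(F_j^{(n)})_{j\ge n}$ on $S_{a_n}$ which is not tame. Its translation numbers are $t_j/t_{n-1}$, where $t_{-1}=1$. Let $g_n$ and $\lambda_n$ be the quantities $g$ and $\lambda$ at this level, and put $A_n=a_nt_{n-1}$. By (5), the $a_n$ grow at least geometrically, and
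$$A_{n+1}\ge(1-Ca_n^{-1/2})\left(1+\frac{g_n}{a_n}\right)A_n.\tag{7}$$
The product of the factors $1-Ca_n^{-1/2}$ is positive, so $A_*=\inf A_n>0$.

For $n\ge1$, condition (6) gives $\lambda_n\le\log\log(1/t_n)\le Ba_n/A_n$. If level $n$ is bad, Proposition 8 therefore yields
$$A_n\le3B,\qquad\frac{g_n}{a_n}\ge\frac{A_*}{18B}.$$
If infinitely many levels were bad, the second inequality and (7) would give $A_n\to\infty$, contradicting the first inequality. So all levels $n\ge n_0$ are good, for some $n_0$.

Put $y_{n_0}=1$, and let $y_{n+1}$ be the number $\tilde y$ that Proposition 9 associates to $y_n$. By (5),
$$\frac{y_{n+1}}{a_{n+1}}\le(1+Ca_n^{-1/2})\,\frac{y_n+3}{a_n}.$$
Taking $n_0$ large enough, we thus have $y_n\le a_n/4$ for all $n\ge n_0$. Given $j\ge n_0$, apply the first assertion of Proposition 9 at level $j$, and the second at levels $j-1,\dots,n_0$. We obtain
$$\sup_{S_1}\frac{|V_j^{(n_0)}|}{t_j/t_{n_0-1}}\le2\prod_{n\ge n_0}\left(1+\frac C{a_n}\right)<\infty.$$
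The bound does not depend on $j$. So level $n_0$ is tame, a contradiction. $\diamond$

## 5. Centralizers of Nonlinearizable Maps.

The examples needed for the converse are provided by the following construction.

**Proposition 10.** *In each of the two cases there is a rule which assigns to positive integers $q_1,\dots,q_{n-1}$ a number $M_n\ge n$, with the following property. Suppose that $q_n\ge M_n$ for all $n$, and put*
$$e_n=E(M_nq_n),\qquad L_m=\{\beta\in\mathbf{R/Z}:\ \operatorname{dist}(\beta,q_n^{-1}\mathbf Z)\le e_n\text{ for all }n\ge m\}.$$
*Then there is a nonlinearizable $f$ with $G(f)\supset\bigcup_mL_m$. For each $m$, the elements of* Cent$(f)$ *with rotation numbers in $L_m$ have lifts with uniformly bounded displacement on a common neighbourhood of the base.*

**Proof:** We impose finitely many lower bounds on each $M_n$. The first is $M_n\ge10/e_{n-1}$, with $e_0=1$. It ensures that $L_1$ contains a Cantor set, hence an irrational number $\alpha$, and that
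$$\sum_{l>n}1/q_l\le e_n/2.\tag{8}$$

Define entire functions $\varphi_n$ by $\varphi_n'=\exp s_n$, where
$$s_n(\zeta)=e^{2\pi nq_n}e^{-2\pi iq_n\zeta}\ \text{ (germ case)},\qquad s_n(\zeta)=\cos(2\pi q_n\zeta)-\log I_0\ \text{ (circle case)}.$$
Here $I_0=\int_0^1e^{\cos2\pi\xi}d\xi$, so that $1<I_0<e/2$. Normalize by $\varphi_n-id\to0$ at the base in the germ case, and by $\varphi_n(0)=0$ in the circle case. The derivative $\varphi_n'$ has period $1/q_n$ and mean $1$, so $\varphi_n$ commutes with the translation by $1/q_n$.

Put $H_0=id$ and $H_n=\varphi_n\circ H_{n-1}$. These maps are entire and have no critical points. For real $\beta$, define $F_{\beta,n}=H_n^{-1}\circ(H_n+\beta)$ near the base. For fixed $m$, the maps $F_{\beta,m-1}$ are all defined on some $S_{c_m}\subset S_1$, with values in $S_1$. We claim that for $\beta\in L_m$ and $n\ge m$, the map $F_{\beta,n}$ extends to $S_{c_m}$ and satisfies there
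$$|F_{\beta,n}-F_{\beta,n-1}|\le2^{-n}.\tag{9}$$

Suppose that this holds up to $n-1$. Then $F_{\beta,n-1}$ takes values in $S_2$. Choose $R>0$ with $H_{n-1}(S_3)\subset S_R$. On $S_{R+1}$ we have
$$|s_n|\le\Gamma:=\exp\big(2\pi q_n(R+n+1)\big).$$
Write $\beta=p/q_n+r$ with $|r|\le e_n$. Let $P$ be the time-$r$ map of the vector field $1/\varphi_n'$, followed by the translation by $p/q_n$. If $M_n$ is large, $P$ is defined on $S_R$, and
$$\varphi_n\circ P=\varphi_n+\beta,\qquad|P-id-\beta|\le e_n(1+e^\Gamma).$$
The last quantity tends to $0$ as $M_n\to\infty$, uniformly in $q_n\ge1$.

On $S_3$, the derivative $H_{n-1}'$ is bounded and bounded away from zero. Hence, for $M_n$ large, the equation $H_{n-1}(\zeta')=P(H_{n-1}(\zeta))$ has a unique solution $\zeta'$ close to $F_{\beta,n-1}(\zeta)$. This solution is holomorphic in $\zeta\in S_{c_m}$ and lies within $2^{-n}$ of $F_{\beta,n-1}(\zeta)$. It is the required extension of $F_{\beta,n}$, and (9) follows.

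By (9), the limits $F_\beta=\lim F_{\beta,n}$ exist, with uniformly bounded displacement on $S_{c_m}$ when $0\le\beta\le1$. They commute near the base, $F_{-\beta}$ is the inverse of $F_\beta$, and $F_\beta$ has translation number $\beta$. It remains to ensure that the map $f$ with lift $F_\alpha$ is nonlinearizable.

*Germ case.* We have $H_n-H_{n-1}=O(z^{q_n})$. So the $H_n$ converge as formal series in $z$, and their limit $H$ is the normalized formal linearization of $F_\alpha$. Moreover
$$\log H_n'=\log H_{n-1}'+e^{2\pi nq_n}z^{q_n}(1+O(z)).$$
The function $\log H_{n-1}'$ is entire in $z$. For $M_n$ large, its coefficient of $z^{q_n}$ therefore has modulus at most $1$. The coefficient of $z^{q_n}$ in $\log H'$ then has modulus at least $e^{2\pi nq_n}-1$, so $H$ diverges.

*Circle case.* We have $|\varphi_n-id|\le1/q_n$ on **R**. So the $H_n$ converge uniformly on **R** to a monotone map $H$ with $H\circ F_\alpha=H+\alpha$. Such a map is unique up to an additive constant. On $q_n^{-1}\mathbf Z$ we have $\varphi_n'=e/I_0>2$. Hence $\max H_n'\ge2\max H_{n-1}'$ for $M_n$ large, and $H_n$ has slope at least $2^{n-1}$ on some interval $J_n$. Take $M_{n+1}$ so large that $|H-H_n|\le|J_n|$. Then $H$ is not Lipschitz, so $f$ is not even $C^1$-linearizable. $\diamond$

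**Proof of Theorem 1:** Subsets of lacunary sets are lacunary. So are their bi-Lipschitz images: a map with constant $\ell$ turns the gap $[E(M/\delta),\delta]$ into a gap containing $[E(M/2\delta),\delta/\ell]$, for $M$ large.

To deduce (i) from (ii) or (iii), it therefore suffices to prove (i) for $A=G(f)$. Write Cent$(f)$ as the increasing union of the following sets $\mathcal C_m$. For germs, $\mathcal C_m$ consists of the elements which are univalent on the disc of radius $1/m$. For the circle, it consists of the elements with a lift $G$ which is holomorphic on $S_{1/m}$, with $|G-id|\le m$ there and $G'\ge1/m$ on **R**. By Koebe's theorems for germs, and Cauchy's estimates for the circle, the maps $k_1^{-1}\circ k_2$ with $k_1,k_2\in\mathcal C_m$ all lie in one set $\mathcal C_{m'}$.

Suppose that the rotation numbers of $\mathcal C_m$ do not form a lacunary set. Then there is $M$ such that, for every $\delta<1/M$, some element of $\mathcal C_{m'}$ has rotation number in $[E(M/\delta),\delta]$. Taking $\delta=t_j/2$ at each step, we obtain a sequence in $\mathcal C_{m'}$ whose rotation numbers satisfy
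$$t_{j+1}\le t_j/2,\qquad t_j\log\log(1/t_{j+1})\le2M.$$
By Theorem 3, $f$ is linearizable, a contradiction. This proves (i).

Conversely, let $A=\bigcup K_n$, where the $K_n$ are increasing and lacunary, and let $\epsilon>0$ be small. We choose inductively integers $q_n$ and smooth diffeomorphisms $\chi_n$ of **R/Z**, starting from $\chi_0=id$. At step $n$, the number $M_n$ of Proposition 10 is already determined, and $\chi_{n-1}(K_n)$ is lacunary. Take $M$ very large, let $\delta$ give a corresponding gap, and put
$$\eta=E(M/\delta),\qquad q_n=\lceil\sqrt M/\delta\rceil.$$
For $M$ large we have $q_n\ge\max(M_n,2^n/\epsilon)$ and $\eta\le\min(e_n/2,\delta/10)$.

The set $\chi_{n-1}(K_n)$ splits into clusters of diameter at most $\eta$, at mutual distances at least $\delta$. Choose one point in each cluster. Using bump functions of width $\delta$ about these points, construct a diffeomorphism $\kappa_n$ which translates each cluster so that its chosen point lands in $q_n^{-1}\mathbf Z$. For $M$ large this can be done with
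$$|\kappa_n-id|\le\frac1{q_n},\qquad|\kappa_n'-1|\le\frac C{q_n\delta}\le\frac C{\sqrt M}\le2^{-n}\epsilon.$$
Put $\chi_n=\kappa_n\circ\chi_{n-1}$.

The $\chi_n$ converge in $C^1$ to a diffeomorphism $\chi$ which is $O(\epsilon)$-close to the identity. The set $\chi_n(K_n)$ lies within $e_n/2$ of $q_n^{-1}\mathbf Z$, and by (8) the later steps move it by at most $e_n/2$. Since the $K_n$ increase, $\chi(K_m)\subset L_m$ for every $m$. Proposition 10 now gives $\chi(A)\subset G(f)$, in either case. $\diamond$

**Proof of Theorem 2:** Suppose that $\gamma(t)\le c/\log\log(1/t)$ near $0$. For each large $M$, a lacunary set is covered by at most $1/\delta$ sets of diameter at most $E(M/\delta)$. The sum of $\gamma$ over these diameters is at most $c/M$. So lacunary sets have zero measure, and by Theorem 1 so does $G(f)$.

Suppose instead that $\limsup_{t\to0}\gamma(t)\log\log(1/t)=\infty$. We construct a lacunary Cantor set $K$ with $\mathcal H^\gamma(K)>0$. Start with one interval of length $\eta_0=1/4$ and mass $m_0=\gamma(\eta_0)$. Suppose that generation $n-1$ consists of intervals of length $\eta_{n-1}$, each of mass $m_{n-1}\le\gamma(\eta_{n-1})$. Choose $\eta_n$ very small, with $\gamma(\eta_n)\log\log(1/\eta_n)$ very large, and put
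$$k=\lceil m_{n-1}/\gamma(\eta_n)\rceil,\qquad d_n=\eta_{n-1}/k,\qquad m_n=m_{n-1}/k\le\gamma(\eta_n).$$
Divide each interval into $k$ equal parts. In each part keep the central interval of length $\eta_n$, and give it mass $m_n$.

We have
$$d_n\log\log(1/\eta_n)\ge\frac{\eta_{n-1}}{2m_{n-1}}\,\gamma(\eta_n)\log\log(1/\eta_n).$$
So we can arrange that $d_n\to0$, that $d_n\log\log(1/\eta_n)\to\infty$, and that $\eta_n<d_n/4$. Two points of the limit set $K$ are at distance either at most $\eta_n$ or more than $d_n/2$. Hence $K$ is lacunary.

An interval of length $s$, with $\eta_n\le s<\eta_{n-1}$, meets at most $s/d_n+2$ intervals of generation $n$. By concavity, its mass is at most
$$s\,\gamma(\eta_{n-1})/\eta_{n-1}+2\gamma(\eta_n)\le3\gamma(s).$$
Therefore $\mathcal H^\gamma(K)>0$. Since $\gamma(2t)\le2\gamma(t)$, bi-Lipschitz images of $K$ also have positive measure. Theorem 1 places such an image in some $G(f)$, in either case. $\diamond$

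We end with the torsion subgroups of [Bi1]. It is shown there that every infinite subgroup of **Q/Z** is the group of rotation numbers of a maximal abelian subgroup of Diff(**C**,0), so that no arithmetic condition arises. If the standard generators are required to share a domain, an arithmetic condition does arise, and it can be stated exactly.

**Theorem 11.** *Let $p_1<p_2<\dots$ be positive integers with $p_k\mid p_{k+1}$. There exist commuting germs $f_k$, of order $p_k$ and rotation number $1/p_k$, which are univalent on a common disc and are not simultaneously linearizable, if and only if*
$$\limsup_{k\to\infty}\frac{\log\log p_{k+1}}{p_k}=\infty.$$

**Proof:** If the upper limit is finite, Theorem 3 applies. If it is infinite, choose inductively $q_n=p_{k_n}$ such that $q_n\ge M_n$ and $1/p_{k_n+1}\le e_n$. Each $1/p_k$ either belongs to $q_n^{-1}\mathbf Z$ or is at most $e_n$. So all the $1/p_k$ lie in $L_1$.

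Let $f$ be given by Proposition 10, and let $f_k\in$ Cent$(f)$ have rotation number $1/p_k$. These germs are univalent on a common disc. They have order $p_k$, because the rotation number is injective on Cent$(f)$. If they were all rotations in some coordinate, then $f$ would commute with rotations of arbitrarily large order, and so would be linear in that coordinate. $\diamond$

## References

[AB] L. AHLFORS, L. BERS, *Riemann's mapping theorem for variable metrics*, Ann. of Math. **72**, 1960, p. 385-404.

[ACE] A. AVILA, D. CHERAGHI, A. ELIAD, *Analytic maps of parabolic and elliptic type with trivial centralisers*, Ann. Inst. H. Poincaré Anal. Non Linéaire, 2022; arXiv:2003.13336.

[BR] S. BAZARBAEV, K. RAKHIMOV, *Exact logarithmic Hausdorff and capacity exponents of the non-Brjuno set*, arXiv:2608.29779.

[Bi1] K. BISWAS, *Maximal abelian torsion subgroups of Diff(**C**,0)*, arXiv preprint, 2009.

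[Bi2] K. BISWAS, *Simultaneous linearization of germs of commuting holomorphic diffeomorphisms*, arXiv:0911.2766.

[Ca] T. CARLEMAN, *Sur une inégalité différentielle dans la théorie des fonctions analytiques*, C. R. Acad. Sci. Paris **196**, 1933, p. 995-997.

[Ch] A. CHÉRITAT, *Relatively compact Siegel disks with non-locally connected boundaries*, arXiv:0906.1048.

[Mo] J. MOSER, *On commuting circle mappings and simultaneous Diophantine approximations*, Math. Z. **205**, 1990, p. 105-121.

[Na] I. NAKAI, *Separatrices for non solvable dynamics on **C**,0*, Ann. Inst. Fourier **44**, 1994, p. 569-599.

[PM1] R. PÉREZ-MARCO, *Sur les dynamiques holomorphes non linéarisables et une conjecture de V. I. Arnold*, Ann. Sci. École Norm. Sup. **26**, 1993, p. 565-644.

[PM2] R. PÉREZ-MARCO, *Nonlinearizable holomorphic dynamics having an uncountable number of symmetries*, Invent. Math. **119**, 1995, p. 67-127.

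[PM3] R. PÉREZ-MARCO, *Total convergence or general divergence in small divisors*, arXiv:math/0009029.

[SR] A. SADULLAEV, K. RAKHIMOV, *Capacity dimension of the Brjuno set*, Indiana Univ. Math. J. **64**, 2015, p. 1829-1834.

[Yo1] J.-C. YOCCOZ, *Petits diviseurs en dimension 1*, Astérisque **231**, 1995.

[Yo2] J.-C. YOCCOZ, *Analytic linearization of circle diffeomorphisms*, Lecture Notes in Math. **1784**, Springer, 2002, p. 125-173.
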